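\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in, centering]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathscr{M}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}

\title[The helical maximal function without smoothness]{Sharp $L^p$ bounds for the helical maximal function without smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the helical maximal theorem to Lipschitz curves in $\R^n$ whose height functions change direction a bounded number of times. The maximal operators of the arcs of such a curve are uniformly bounded on $L^p$ if and only if the widths of the arcs satisfy a doubling condition of order less than $p$. For curves with doubling curvature measures we also prove the restricted weak type bound at the critical exponent, when it exceeds $2$. In particular, the range $p>n$, obtained by Gan--Oh--Shin for smooth nondegenerate curves, holds for nondegenerate curves of class $C^n$, with an endpoint bound when $n\ge3$. The proof is self-contained and uses no decoupling.
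\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, and let $\gamma:[0,1]\to\R^n$ be a Lipschitz curve that does not lie in a hyperplane. We study the operators
\begin{equation}
 A_tf(x)=\int_0^1f(x-t\gamma(s))\,ds,\qquad \M_\gamma f(x)=\sup_{t>0}A_t|f|(x).
\end{equation}
For $\xi\in\R^n$ and an interval $I\subset[0,1]$, the width of $\gamma(I)$ in the direction $\xi$ is
\[
 |\xi|_I:=\sup_{s,s'\in I}\xi\cdot(\gamma(s)-\gamma(s')).
\]
We call $\gamma$ \emph{tame} if there is an $N$ such that, for all $\xi\in\R^n$ and $c\in\R$, one can divide $[0,1]$ into at most $N$ intervals on which $\xi\cdot\gamma(s)-cs$ is monotone. For a real number $m$, we call $\gamma$ \emph{$m$-doubling} if there is a $C_0$ such that
\begin{equation}\label{eq:doubling}
 |\xi|_J\le C_0\big(|J|/|I|\big)^m|\xi|_I\qquad(\xi\in\R^n,\ I\subset J\subset[0,1]).
\end{equation}
For instance, polynomial curves of degree $d$ are tame and $d$-doubling. By an \emph{arc} of $\gamma$ we mean a curve $s\mapsto\gamma(s_J+|J|s)-\gamma(s_0)$, $s\in[0,1]$, where $J\subset[0,1]$ is a closed interval with left endpoint $s_J$, and $s_0\in J$.

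The following theorem is the main result of the paper.

\begin{theorem}\label{thm:main}
Let $\gamma$ be tame and let $1\le p<\infty$.
\begin{enumerate}
\item If $\gamma$ is $m$-doubling for some $m<p$, then $\|\M_\gamma f\|_{L^p(\R^n)}\le C_{p,\gamma}\|f\|_{L^p(\R^n)}$.
\item The maximal operators of the arcs of $\gamma$ are uniformly bounded on $L^p(\R^n)$ if and only if $\gamma$ is $m$-doubling for some $m<p$.
\end{enumerate}
\end{theorem}

For the rough analogues of nondegenerate curves we can compute the critical exponent and reach it. Let $\omega_1=ds,\omega_2,\dots,\omega_n$ be probability measures on $[0,1]$ that are doubling, that is, $\omega_j(J)\le C\omega_j(I)$ whenever $I\subset J$ and $|J|\le2|I|$. We say that $\gamma$ has \emph{doubling curvatures} if it is the image, under an invertible affine map, of the curve with coordinates
\begin{equation}\label{eq:iterated}
 \int_0^sd\omega_1(s_1)\int_0^{s_1}d\omega_2(s_2)\cdots\int_0^{s_{j-1}}d\omega_j(s_j),\qquad 1\le j\le n.
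\end{equation}
Such iterated integrals are the classical normal form of a Chebyshev system \cite{KaS}. Lebesgue measures give the moment curve. We put $W_j(I):=\omega_1(I)\cdots\omega_j(I)$ and $W_0(I):=1$.

\begin{theorem}\label{thm:endpoint}
A curve $\gamma$ with doubling curvatures is tame. It is $m$-doubling if and only if, for some $C$,
\begin{equation}\label{eq:W}
 W_n(J)\le C\big(|J|/|I|\big)^mW_n(I)\qquad(I\subset J\subset[0,1]).
\end{equation}
For $m>2$, condition \eqref{eq:W} holds if and only if the maximal operators of the arcs are uniformly of restricted weak type $(m,m)$. In that case
\[
 |\{\M_\gamma\mathbf 1_E>\lambda\}|\le C_{m,\gamma}\lambda^{-m}|E|\qquad(E\subset\R^n\text{ Borel},\ \lambda>0).
\]
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item Let $\gamma\in C^n([0,1];\R^n)$ satisfy $\det(\gamma',\dots,\gamma^{(n)})\ne0$ everywhere. Then $\M_\gamma$ is bounded on $L^p$ if and only if $p>n$. If $n\ge3$, it is of restricted weak type $(n,n)$.
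\item For every real $m>n$ there is a $C^1$ curve in $\R^n$, with $\gamma''=0$ almost everywhere, whose maximal operator is of restricted weak type $(m,m)$ and is bounded on $L^p$ if and only if $p>m$.
\end{enumerate}
\end{corollary}

For smooth nondegenerate curves, the range $p>n$ is due to Bourgain \cite{B86} when $n=2$. After the work of Pramanik--Seeger \cite{PS}, the case $n=3$ was settled by Ko--Lee--Oh \cite{KLO1} and by Beltran--Guo--Hickman--Seeger \cite{BGHS}. The restricted weak type $(2,2)$ bound fails for the circle \cite{STW}, so the hypothesis $m>2$ in Theorem~\ref{thm:endpoint} is needed.

For $n\ge4$, local smoothing gave the ranges $p>2n-2$ (Ko--Lee--Oh \cite{KLO2}) and $p>2n-4$ (Gan--Maldague--Oh \cite{GMO}). By an example of Beltran--Hickman \cite{BH}, it cannot give more. For $n\ge5$, Oh--Woo \cite{OW} passed this barrier and reached $p>2n-4-\epsilon_0$. Gan--Oh--Shin \cite{GOS} then obtained $p>n$ in every dimension. Theirs is the closest earlier result. It concerns $C^\infty$ nondegenerate curves, and its proof uses refined decoupling and the $\ell^{p/2}$ estimates of \cite{GMO}.

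Our results contain the maximal theorems of \cite{OW,GOS}, and replace smoothness and nondegeneracy by a condition on widths. They have two limitations. The necessity statements in Theorems~\ref{thm:main} and~\ref{thm:endpoint} concern the family of all arcs, rather than the single operator $\M_\gamma$. Also, we do not know whether the endpoint bound holds for every tame curve.
\medskip

Following \cite{KLO1,OW,GOS}, we estimate the averages on $n$-dimensional subsets of $\R^{n+1}$.

\begin{definition}
A Borel measure $\nu$ on $\R^n\times[1,2)$ is called $n$-dimensional if $\nu(B(z,r))\le r^n$ for all $z$ and $r$. Given $N$, $m$ and $C_0\ge\sqrt n$, let $\mathfrak C$ be the class of curves that are tame with constant $N$, satisfy \eqref{eq:doubling}, and are normalized by $|\gamma|\le C_0$ and $|\xi|_{[0,1]}\ge C_0^{-1}|\xi|$.
\end{definition}

\begin{theorem}\label{thm:fractal}
Let $\gamma\in\mathfrak C$, let $\nu$ be $n$-dimensional, and let $m<p<m+1$, $\epsilon>0$ and $R\ge1$. Then
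\begin{equation}
 \|A_tf(x)\|_{L^p(d\nu(x,t))}\lesssim_{p,\epsilon}R^{\frac1p-\frac1m+\epsilon}\|f\|_{L^p(\R^n)}
\end{equation}
for every Schwartz function $f$ with Fourier support in $\{R/2\le|\xi|\le2R\}$. If $\gamma$ has doubling curvatures, one may take $\epsilon=0$.
\end{theorem}

By John's theorem we can choose, for each interval $I$, an invertible matrix $L_I$ with $|L_I^T\xi|\le|\xi|_I\le\sqrt n\,|L_I^T\xi|$. Any such choice is allowed. Put
\begin{equation}
 \Lambda_I(x,t):=\big(L_I^{-1}(x-t\gamma(s_I)),\,t\big),\qquad
 \mathbb P_I:=\big\{\Lambda_I^{-1}\big((y+[0,1)^n)\times[1,2)\big):y\in\Z^n\big\}.
\end{equation}
The members of $\mathbb P_I$ are called planks, and they tile $\R^n\times[1,2)$. For the moment curve their dimensions are $1\times|I|\times\dots\times|I|^n$. Let $\mathbb P(\rho)$ be the union of the families $\mathbb P_I$ over the dyadic intervals $I$ of length $\rho$. Theorem~\ref{thm:fractal} rests on the following inequality.

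\begin{theorem}\label{thm:planks}
Let $\gamma\in\mathfrak C$, let $\nu$ be $n$-dimensional, and let $1\le p<m+1$ and $\epsilon>0$. For every dyadic $\rho\le1$ and all $c_P\ge0$,
\begin{equation}
 \int\Big(\sum_{P\in\mathbb P(\rho)}c_P\mathbf 1_P\Big)^pd\nu\lesssim_{p,\epsilon}\rho^{-m-\epsilon}\sum_{P\in\mathbb P(\rho)}c_P^p\,|P|.
\end{equation}
If $\gamma$ has doubling curvatures, one may take $\epsilon=0$.
\end{theorem}

A weighted Kakeya-type estimate of a different form is also the main ingredient of \cite{GOS}. We prove Theorem~\ref{thm:planks} by recording covering numbers as a Lipschitz function of two scales, one for $t$ and one for $s$. One-variable functions of this kind are familiar in fractal geometry; see for example \cite{KeS}. At almost every pair of scales the configuration has a product structure. If $t$ and $s$ together have dimension greater than one there, this structure forces the configuration to fill all $n$ spatial directions. This step is modeled on the high entropy argument of Einsiedler--Katok \cite{EK}.

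\subsection{Structure of the paper}
Section~\ref{sec:max} derives the maximal bounds from Theorem~\ref{thm:fractal} and proves the necessary conditions. Section~\ref{sec:red} reduces Theorem~\ref{thm:fractal} to Theorem~\ref{thm:planks}. Section~\ref{sec:prelim} contains an incidence estimate and a pigeonholing lemma, which are used in Section~\ref{sec:proof} to prove Theorem~\ref{thm:planks}.

\subsection{Notation}
Implicit constants may depend on $n,m,N,C_0$ and on the exponents in use. For curves with doubling curvatures, they may also depend on the doubling constants of the $\omega_j$. They do not depend on $\gamma$ in any other way. We write $\mathcal D_j$ for the set of dyadic subintervals of $[0,1)$ of length $2^{-j}$, $3I$ for the concentric triple of $I$, and $\osc_I$ for $\sup_I-\inf_I$. Maximal estimates are proved for $0\le f\in C_c^\infty$. They pass to lower semicontinuous functions by monotone convergence, and then to Borel functions by majorization.

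\section{Theorem~\ref{thm:fractal} implies Theorems~\ref{thm:main} and~\ref{thm:endpoint}}\label{sec:max}

\subsection{Rescaling and elementary properties}
Every tame $m$-doubling curve belongs to $\mathfrak C$ once $C_0$ is large enough. If $\gamma\in\mathfrak C$, then the image under $L_J^{-1}$ of any arc over $J$ is again in $\mathfrak C$. In particular,
\begin{equation}\label{eq:rescaled}
 \gamma_J(s):=L_J^{-1}\big(\gamma(s_J+|J|s)-\gamma(s_J)\big)\in\mathfrak C.
\end{equation}

\begin{lemma}\label{lem:basic}
Let $\gamma\in\mathfrak C$, $\xi\neq0$, $\phi=\xi\cdot\gamma$ and $\lambda>0$. Put $\Ran(I):=[\operatorname{ess\,inf}_I\phi',\operatorname{ess\,sup}_I\phi']$.
\begin{enumerate}
\item For any family of nonoverlapping intervals, $\sum_I|\Ran(I)\cap[-\lambda,\lambda]|\le2N\lambda$. Moreover, $m\ge2$.
\item One can divide $[0,1]$ into at most $2N$ intervals, each of which is \emph{steep} or \emph{flat}. On a steep interval, $\phi'\ge\lambda$ a.e.\ or $\phi'\le-\lambda$ a.e. On a flat interval, $|\phi'|\le\lambda$ a.e., and its length is $\lesssim(\lambda/|\xi|)^{1/(m-1)}$.
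\item There is a $\beta\in(0,1]$, depending only on $\mathfrak C$, such that for $I\subset J$,
\[
 \|L_J^{-1}L_I\|\lesssim(|I|/|J|)^\beta,\qquad\|L_I^{-1}L_J\|\lesssim(|J|/|I|)^m.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $c$ is interior to $\Ran(I)$, then $\phi(s)-cs$ is not monotone on $I$. For each $c$ this happens for at most $N$ of the intervals, and we integrate in $c$. Applying this bound to the coordinates of the Lipschitz curve $\gamma$, we find $I\in\mathcal D_j$ on which $\gamma'$ varies by $O_\gamma(2^{-j})$. A unit vector $\xi$ orthogonal to $\int_I\gamma'$ then satisfies $2^{-jm}\lesssim|\xi|_I\lesssim_\gamma2^{-2j}$. Hence $m\ge2$.

(2) Take the common refinement of the partitions for $\phi(s)\pm\lambda s$. On an interval $I$ that is not steep we have $|\phi'|\le\lambda$, and so $|I|^m|\xi|\lesssim|\xi|_I\le\lambda|I|$.

(3) The second bound restates \eqref{eq:doubling}. For the first, let $V(I):=\int_I|\phi'|$, so that $|\xi|_I\le V(I)\le N|\xi|_I$. If $|I|\le|J|/2$, then $J\setminus I$ contains an interval of length $|J|/4$. Thus $V(I)\le(1-c)V(J)$ by \eqref{eq:doubling}. Iteration gives $|\xi|_I\lesssim(|I|/|J|)^\beta|\xi|_J$.
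\end{proof}

For $I\subset J$ and $\tilde s_I:=(s_I-s_J)/|J|$, a direct computation gives
\begin{equation}\label{eq:transition}
 \Lambda_J\Lambda_I^{-1}(y,t)=\big(L_J^{-1}L_Iy+t\gamma_J(\tilde s_I),\,t\big).
\end{equation}
It follows that
\begin{equation}\label{eq:norms}
 \|\Lambda_J\Lambda_I^{-1}\|\lesssim1,\qquad\|\Lambda_I\Lambda_J^{-1}\|\lesssim(|J|/|I|)^m,\qquad\|\Lambda_I^{-1}\|\lesssim1,\qquad\|\Lambda_I\|\lesssim|I|^{-m}.
\end{equation}

Let $\mu$ be the image of Lebesgue measure on $[0,1]$ under $\gamma\in\mathfrak C$. We claim that
\begin{equation}\label{eq:vdc}
 |\widehat\mu(\xi)|+|\nabla\widehat\mu(\xi)|\lesssim(1+|\xi|)^{-1/m}.
\end{equation}
Apply Lemma~\ref{lem:basic}(2) with $\lambda=|\xi|^{1/m}$. The flat intervals have length $O(1/\lambda)$. On a steep interval $I$, say with $\phi'\ge\lambda$, we have
\[
 \int_Ie^{-i\phi}\,ds=\int_\lambda^\infty\int_{I\cap\{\phi'<c\}}e^{-i\phi}\phi'\,ds\,\frac{dc}{c^2}.
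\]
For almost every $c$, the inner domain is a union of at most $N$ intervals, up to a null set. So the inner integral is $O(1)$, and the bound for $\widehat\mu$ follows. It implies the bound for $\nabla\widehat\mu$, because $\widehat\mu$ is the convolution of itself with a fixed Schwartz function.

\subsection{Curves with doubling curvatures}
Condition \eqref{eq:iterated} says that the functions $\ell_0=\xi\cdot\gamma+c$ are exactly those for which there are continuous $\ell_1,\dots,\ell_n$ with
\begin{equation}\label{eq:chain}
 d\ell_{j-1}=\ell_j\,d\omega_j\quad(1\le j\le n),\qquad\ell_n\text{ constant}.
\end{equation}
This description shows that arcs inherit the property, with the same doubling constants. At any one point, the values of $\ell_0,\dots,\ell_n$ may be prescribed freely. The argument for Lemma~\ref{lem:basic}(3) also gives $\omega_j(I)\lesssim(|I|/|J|)^{\beta_0}\omega_j(J)$ for $I\subset J$, with some $\beta_0\in(0,1]$.

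\begin{lemma}\label{lem:curv}
If $\gamma$ has doubling curvatures, then it is tame, and
\begin{equation}\label{eq:widths}
 |\xi|_I\sim\sum_{j=1}^nW_j(I)\,|\ell_j(s_0)|\qquad(s_0\in I).
\end{equation}
Consequently, $\gamma$ is $m$-doubling if and only if \eqref{eq:W} holds.
\end{lemma}

\begin{proof}
If $\ell_j$ has $r$ intervals of monotonicity, then $\ell_{j-1}$ has at most $2r$. Since $s$ is itself one of the functions $\ell_0$, the curve is tame.

Clearly $\osc_I\ell_{j-1}\le\omega_j(I)\sup_I|\ell_j|$. We prove the reverse inequality, up to a constant, by downward induction on $j$. It is trivial for $j=n$. If it holds for $j+1$, then for $I'\subset I$,
\[
 \osc_{I'}\ell_j\le\omega_{j+1}(I')\sup_I|\ell_{j+1}|\lesssim(|I'|/|I|)^{\beta_0}\sup_I|\ell_j|.
\]
So $|\ell_j|\ge\frac12\sup_I|\ell_j|$ on some interval $I'$ with $|I'|\sim|I|$. Integrating over $I'$ proves the claim for $j$. Iterating the two inequalities gives \eqref{eq:widths}.

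Finally, $W_j(J)/W_j(I)$ increases with $j$. By \eqref{eq:widths}, $\sup_\xi|\xi|_J/|\xi|_I\sim W_n(J)/W_n(I)$.
\end{proof}

\subsection{Applying Theorem~\ref{thm:fractal}}
Replacing $\gamma$ by an invertible linear image does not change the norms of $\M_\gamma$. So it is enough to prove the bounds in Theorems~\ref{thm:main} and~\ref{thm:endpoint} uniformly for $\gamma\in\mathfrak C$.

Let $\Pi_l$ be Littlewood--Paley projections to $\{2^{l-1}\le|\xi|\le2^{l+1}\}$. For $t\sim2^j$, the contribution to $A_tf$ of the frequencies $|\xi|\lesssim2^{-j}$ is dominated by the Hardy--Littlewood maximal function. Hence, for $f\ge0$,
\[
 \M_\gamma f\lesssim\M_{\rm HL}f+\sum_{k\ge1}G_kf,\qquad G_kf:=\sup_{j\in\Z}\ \sup_{2^j\le t<2^{j+1}}|A_t\Pi_{k-j}f|.
\]
For any measurable $t:\R^n\to[1,2)$, the image of Lebesgue measure under $x\mapsto(x,t(x))$ is a fixed multiple of an $n$-dimensional measure. So Theorem~\ref{thm:fractal} controls the supremum over $1\le t<2$. Scaling and the inequality $\sum_l\|\Pi_lf\|_p^p\lesssim\|f\|_p^p$, valid for $p\ge2$, now give
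\begin{equation}\label{eq:Gk}
 \|G_kf\|_p\lesssim2^{k(\frac1p-\frac1m+\epsilon)}\|f\|_p\qquad(m<p<m+1).
\end{equation}
This is summable for small $\epsilon$. Interpolation with $L^\infty$ covers all $p>m$.

Suppose that $\gamma$ has doubling curvatures and $m>2$. Then \eqref{eq:Gk} holds with $\epsilon=0$. It also holds with $p=2$ and $\epsilon=0$, by \eqref{eq:vdc} and the inequality $\sup_{[1,2]}|F|^2\le\int_1^2(|F|^2+2|FF'|)$. We use Bourgain's summation argument \cite{B85}. Let $0\le f\le\mathbf 1_E$ and $0<\lambda<1$, and split the sum at $2^K\sim\lambda^{-m}$. Then
\[
 \Big|\Big\{\sum_kG_kf>\lambda\Big\}\Big|\lesssim\big(\lambda^{-2}2^{K(1-2/m)}+\lambda^{-p}2^{K(1-p/m)}\big)|E|\lesssim\lambda^{-m}|E|.
\]
This proves the restricted weak type bound.

\subsection{The necessary conditions}
We use the standard slab example. Let $\gamma$ be any continuous curve and let $|\xi|=1$. Take intervals $[0,1]=I_0\supset\dots\supset I_K\ni s_*$ with $|I_k|=2^{-k}$, and positive numbers $w_k\ge|\xi|_{I_k}$. Let $E=\{x:|\xi\cdot x|<2,\ |x|<2r\}$, with $r$ large. If $|x|<r$ and $\xi\cdot x=t\,\xi\cdot\gamma(s_*)$ for some $0<t\le1/w_k$, then $\M_\gamma\mathbf 1_E(x)\ge2^{-k}$. Such points fill a set of measure $\gtrsim|\xi\cdot\gamma(s_*)|\,|E|/w_k$. Therefore
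\begin{equation}\label{eq:knapp}
 |\xi\cdot\gamma(s_*)|\sum_{k=0}^K\frac{2^{-kp}}{w_k}\lesssim\|\M_\gamma\|_{L^p\to L^p}^p.
\end{equation}
A restricted weak type $(p,p)$ bound controls each single term on the left.

Suppose that the arcs have uniformly bounded operators on $L^p$. Let $I_0\supset\dots\supset I_K\ni s_*$ be closed intervals with $|I_k|=2^{-k}|I_0|$ and $|\xi|_{I_0}>0$. For each $k$ there is an $s_0\in I_k$ with $|\xi\cdot(\gamma(s_*)-\gamma(s_0))|\ge\frac12|\xi|_{I_k}$. Apply \eqref{eq:knapp} to the corresponding arc over $I_k$. We find that the numbers $b_k:=2^{-kp}/|\xi|_{I_k}$ are finite, and that $\sum_{l\ge k}b_l\le Cb_k$.

The tails $\sum_{l\ge k}b_l$ therefore shrink by the factor $1-1/C$ at each step. So $b_K\lesssim2^{-cK}b_0$ for a fixed $c>0$. This is \eqref{eq:doubling} with $m=p-c$ when $|J|/|I|$ is a power of two, and the general case follows by shrinking $I$. In the same way, a uniform restricted weak type $(p,p)$ bound gives $b_K\lesssim b_0$, so that $\gamma$ is $p$-doubling. This completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:endpoint}.

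\subsection{Proof of Corollary~\ref{cor}}
(1) Near a given point we may assume $\gamma_1'>0$, after a linear change of coordinates. The curve $(\gamma_j'/\gamma_1')_{j=2}^n$ is $C^{n-1}$ and nondegenerate in $\R^{n-1}$, since its determinant is $(\gamma_1')^{-n}\det(\gamma',\dots,\gamma^{(n)})$. By induction on $n$, the description \eqref{eq:chain} holds near the point, with $\omega_1=\gamma_1'\,ds$ and with measures $\omega_j$ of continuous positive density. Take $\gamma_1$ as the new parameter. We see that $\gamma$ is covered by finitely many curves with doubling curvatures and $W_n(I)\sim|I|^n$. The bounds follow from Theorems~\ref{thm:main} and~\ref{thm:endpoint}.

There is a point $s_*$ at which $\gamma\notin\operatorname{span}(\gamma',\dots,\gamma^{(n-1)})$. Otherwise $\gamma=\sum_{j=1}^{n-1}c_j\gamma^{(j)}$ with $c_j\in C^1$, and differentiation gives successively $c_{n-1}=0,\dots,c_1=0$, which is absurd. Choose $\xi$ orthogonal to this span at $s_*$, and take $w_k=C2^{-kn}$. Then \eqref{eq:knapp} forces $p>n$.

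(2) Put $b=(m-1)/(n-1)>1$ and $w=3^{-b}$. Let $\omega$ divide the mass of each triadic interval among its thirds in the proportions $w,1-2w,w$. This measure is singular, and adjacent triadic intervals of equal length have comparable masses. Hence $\omega(J)\lesssim(|J|/|I|)^b\omega(I)$ for $I\subset J$, and $\omega([0,s])\sim s^b$. Take $\omega_2=\dots=\omega_n=\omega$ in \eqref{eq:iterated}, and add $1$ to the last coordinate. Then $\gamma_j'(s)=\omega([0,s])^{j-1}/(j-1)!$, so $\gamma\in C^1$ and $\gamma''=0$ a.e. Condition \eqref{eq:W} holds, which gives the bounds. The necessity of $p>m$ follows from \eqref{eq:knapp} with $s_*=0$, $\xi=(0,\dots,0,1)$ and $w_k=C2^{-km}$. \qed

\section{Reduction to Theorem~\ref{thm:planks}}\label{sec:red}

For bounded $R$, Theorem~\ref{thm:fractal} follows from the bound $|A_tf|\lesssim|f|*(1+|\cdot|)^{-n-1}$. So let $R$ be large. Throughout this section $|\xi|\sim R$ and $1\le t\le2$.

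\subsection{Decomposition of the multiplier}
Fix a small $\kappa>0$ and set $\Theta_j:=\max(1,2^jR^{-1/m})^\kappa$. For each $\xi$, we shall cut the curve into pieces $I\in\mathcal D_j$ with $|\xi|_I\sim\Theta_j$.

Let $\iota_j$ be the uniform probability density on $[-2^{-j-1},2^{-j-1}]$, and let $\eta_j:=\iota_j*\iota_{j+1}*\cdots$. Then $\eta_j=2^j\eta_0(2^j\cdot)$ is smooth and supported in $[-2^{-j},2^{-j}]$. For $s\in\R$, let $I_j(s)$ be the member of $\mathcal D_j$ containing $s$, or the nearest one if $s\notin[0,1)$. Take $\chi\in C_c^\infty(\R^n)$ equal to $1$ on the unit ball, and define
\[
 \mu_j(s,\xi):=\int_0^1\eta_j(s-u)e^{-i\xi\cdot\gamma(u)}\,du,\qquad
 \chi_j(s,\xi):=\chi\big(\Theta_j^{-1}L_{I_j(s)}^T\xi\big),\qquad
 q_j:=\chi_j-\iota_{j-1}*\chi_{j-1}.
\]
Convolutions are taken in $s$. Since $\mu_{j-1}=\iota_{j-1}*\mu_j$, we have
\[
 \int\mu_j(s,t\xi)q_j(s,\xi)\,ds=\int\mu_j(s,t\xi)\chi_j(s,\xi)\,ds-\int\mu_{j-1}(s,t\xi)\chi_{j-1}(s,\xi)\,ds.
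\]
On $|\xi|\sim R$ we have $\chi_0=0$, and $\chi_j=1$ for large $j$. So these integrals sum over $j\ge1$ to $\widehat\mu(t\xi)$. For $I\in\mathcal D_j$, put
\[
 a_I(t,\xi):=2^je^{it\xi\cdot\gamma(s_I)}\int_{\{s:I_j(s)=I\}}\mu_j(s,t\xi)q_j(s,\xi)\,ds,\qquad F_I(\cdot,t):=\big(a_I(t,\cdot)\widehat f\,\big)^\vee.
\]
We obtain the finite decomposition
\begin{equation}\label{eq:decomp}
 A_tf(x)=\sum_{j\ge1}2^{-j}\sum_{I\in\mathcal D_j}F_I(x-t\gamma(s_I),t).
\end{equation}
By \eqref{eq:doubling}, all the intervals that occur in $q_j(s,\xi)$ have comparable widths. Hence
\begin{equation}\label{eq:support}
 a_I(t,\xi)=0\quad\text{unless}\quad C^{-1}\Theta_j\le|\xi|_I\le C\Theta_j.
\end{equation}
Since $|\xi|_I\gtrsim R2^{-jm}$, only the terms with $2^j\gtrsim R^{1/m}$ occur in \eqref{eq:decomp}.

\begin{lemma}\label{lem:orth}
We have $\sum_{I\in\mathcal D_j}\big(|a_I(t,\xi)|+|\partial_ta_I(t,\xi)|\big)^2\lesssim_\kappa\Theta_j^3$.
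\end{lemma}

\begin{proof}
Write $\Theta=\Theta_j$ and $\phi=\xi\cdot\gamma$. Let $\mathcal I$ be the set of intervals satisfying the inequalities in \eqref{eq:support}. Only points $u\in3I$ contribute to $a_I$, and $|\phi(u)-\phi(s_I)|\lesssim\Theta$ for these points. So $|a_I|+|\partial_ta_I|\lesssim\Theta$. We may therefore remove the first and last intervals of $\mathcal D_j$ from $\mathcal I$.

For $I\in\mathcal I$, let $b_I:=\min(1,2^{-j}|\Ran(3I)|)$, and let $c_I$ be the mean of $\phi'$ on $I$. Then $2^{-j}|c_I|\le C\Theta$. If $b_I<1$, then $\phi(u)-\phi(s_I)=c_I(u-s_I)+O(b_I)$ on $3I$, and hence $1+2^{-j}|c_I|\gtrsim\Theta$. Replacing the phase by this linear function changes $a_I$ and $\partial_ta_I$ by $O(\Theta b_I)$. With the linear phase, we use the rapid decay of $\widehat{\eta_0}$. In all cases,
\begin{equation}\label{eq:aI}
 |a_I|+|\partial_ta_I|\lesssim_K\Theta b_I+\Theta^{-K}\qquad\text{for every }K.
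\end{equation}

Set $\lambda:=(C+1)2^j\Theta$. Since $c_I\in\Ran(3I)$, we have $|\Ran(3I)\cap[-\lambda,\lambda]|\ge2^jb_I$. Lemma~\ref{lem:basic}(1) gives $\sum_{I\in\mathcal I}b_I\lesssim\Theta$. Next, no $I\in\mathcal I$ is contained in a steep interval of Lemma~\ref{lem:basic}(2). Hence
\[
 \#\mathcal I\lesssim1+2^j(\lambda/R)^{\frac1{m-1}}\lesssim1+(\Theta2^{jm}/R)^{\frac1{m-1}}\lesssim\Theta^{1+m/\kappa}.
\]
Now square \eqref{eq:aI}, sum over $\mathcal I$, and take $K$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fractal} assuming Theorem~\ref{thm:planks}}
For $P\in\mathbb P_I$, let
\[
 c_P:=\sup_{(x,t)\in P}|F_I(x-t\gamma(s_I),t)|.
\]
This is the supremum of $|F_I(L_Iy,t)|$ over a unit cube in $(y,t)$. As a function of $y$, $F_I(L_Iy,t)$ has Fourier support in a ball of radius $O(\Theta_j)$ about the origin. Apply the one-dimensional Sobolev inequality in each variable, then Plancherel's theorem and Lemma~\ref{lem:orth}. This gives
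\begin{equation}\label{eq:cP}
 \sum_{P\in\mathbb P(2^{-j})}c_P^p\,|P|\lesssim\Theta_j^{2n+3}\|f\|_p^p
\end{equation}
for $p=2$. The multipliers $q_j(s,\cdot)$ have kernels of bounded $L^1$ norm, so $c_P\lesssim\|f\|_\infty$. We compose with a smooth projection to $|\xi|\sim R$ and interpolate. Then \eqref{eq:cP} holds for all $2\le p<\infty$.

We may assume that $\epsilon+(2n+3)\kappa<p-m$. By \eqref{eq:decomp}, Theorem~\ref{thm:planks} and \eqref{eq:cP},
\[
 \|A_tf\|_{L^p(\nu)}\lesssim\sum_{2^j\gtrsim R^{1/m}}2^{-j(1-\frac{m+\epsilon}p)}\Theta_j^{\frac{2n+3}p}\|f\|_p\lesssim R^{\frac1p-\frac1m+\frac\epsilon{mp}}\|f\|_p.
\]
Here $\epsilon=0$ is allowed whenever it is allowed in Theorem~\ref{thm:planks}. \qed

\section{Preliminaries for the proof of Theorem~\ref{thm:planks}}\label{sec:prelim}

\subsection{An incidence estimate}
The next lemma says that a point--line configuration with a product structure fills the spatial directions. The proof is a high--low argument as in \cite{GSW}. The high part is treated in the spirit of Falconer's bound for exceptional projections \cite{Fal}.

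\begin{lemma}\label{lem:incidence}
Let $\gamma\in\mathfrak C$ and $0<\delta\le1\le K$, and let $\alpha,\alpha'\in(0,1]$ satisfy $\alpha+\alpha'>1$. Let $\mathcal T,\mathcal S\subset[0,1]$ be finite sets such that, for every interval $U$ with $|U|\ge\delta$,
\begin{equation}\label{eq:frostman}
 \#(\mathcal T\cap U)\le K|U|^\alpha\#\mathcal T,\qquad\#(\mathcal S\cap U)\le K|U|^{\alpha'}\#\mathcal S.
\end{equation}
Let $\mathcal X\subset\delta\Z^n\times\mathcal T$ and $\mathcal Y\subset\delta\Z^n\times\mathcal S$ be finite and nonempty. Call $(x,t)$ and $(y,s)$ incident if $|x-t\gamma(s)-y|\le C_1\delta$. Suppose that each element of $\mathcal X$ is incident to at least $K^{-1}\#\mathcal S$ elements of $\mathcal Y$, and that each element of $\mathcal Y$ is incident to at least $K^{-1}\#\mathcal T$ elements of $\mathcal X$. Then
\[
 \#\mathcal X\gtrsim_{\alpha,\alpha',C_1}K^{-C}\delta^{-n}\#\mathcal T,\qquad C=C(n,m,\alpha,\alpha').
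\]
\end{lemma}

\begin{proof}
Give $\mathcal T$ and $\mathcal S$ their uniform probability measures $\tau$ and $\tau'$. For $u\in L^2(\tau)$, let $Eu(y):=\int u(t)e^{-ity}\,d\tau(t)$. We first show that, for some $c=c(m,\alpha,\alpha')>0$,
\begin{equation}\label{eq:fup}
 \|Eu(\xi\cdot\gamma(\cdot))\|_{L^2(\tau')}\lesssim K|\xi|^{-c}\|u\|_{L^2(\tau)}\qquad(1\le|\xi|\le\delta^{-1}).
\end{equation}
Normalize $\|u\|_{L^2(\tau)}=1$, so that $|Eu|\le1$. Put $R=|\xi|$ and $\eta=(\alpha+\alpha'-1)/2$, and apply Lemma~\ref{lem:basic}(2) with $\lambda=R^{1-\eta}$. The flat intervals have $\tau'$-measure $\lesssim KR^{-\alpha'\eta/(m-1)}$, which is acceptable.

In a steep interval, the set where $\xi\cdot\gamma$ lies in a given unit interval has $\tau'$-measure at most $K\lambda^{-\alpha'}$. So the steep intervals contribute to the square of the norm at most a constant times
\[
 K\lambda^{-\alpha'}\sum_{|j|\lesssim R}\sup_{[j,j+1]}|Eu|^2\lesssim K\lambda^{-\alpha'}\int_{|y|\lesssim R}\big(|Eu|^2+|(Eu)'|^2\big)\,dy.
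\]
Majorize the indicator of the domain by a nonnegative function with Fourier support in $[-1/R,1/R]$. The last integral is then
\[
 \lesssim R\iint_{|t-t'|\le1/R}|u(t)u(t')|\,d\tau\,d\tau\lesssim KR^{1-\alpha}.
\]
The steep contribution is thus $\lesssim K^2R^{-\eta}$, and \eqref{eq:fup} follows.

Let $\mathcal J$ be the number of incidences. Choose a Schwartz function $\varphi\ge0$ with $\varphi(x)\ge1$ for $|x|\le C_1$ and $\operatorname{supp}\widehat\varphi\subset B(0,1)$. Put
\[
 u_t(\xi):=\sum_{x:(x,t)\in\mathcal X}e^{ix\cdot\xi},\qquad v_s(\xi):=\sum_{y:(y,s)\in\mathcal Y}e^{-iy\cdot\xi}.
\]
Fourier inversion gives
\[
 \mathcal J\le\sum_{\mathcal X\times\mathcal Y}\varphi\Big(\frac{x-t\gamma(s)-y}\delta\Big)\lesssim\delta^n\int_{|\xi|\le1/\delta}\Big|\sum_{t\in\mathcal T}\sum_{s\in\mathcal S}u_t(\xi)v_s(\xi)e^{-it\xi\cdot\gamma(s)}\Big|\,d\xi.
\]
By Parseval's identity, $\delta^n\int_{|\xi|\le1/\delta}\sum_t|u_t|^2\lesssim\#\mathcal X$, and similarly for $v_s$. Let $B\ge1$. Use the trivial bound for $|\xi|\le B$, and use \eqref{eq:fup} and Cauchy--Schwarz for $|\xi|>B$. We get
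\[
 \mathcal J\lesssim(B\delta)^n\#\mathcal X\,\#\mathcal Y+KB^{-c}(\#\mathcal X\,\#\mathcal S\,\#\mathcal Y\,\#\mathcal T)^{1/2}.
\]
By hypothesis, $\#\mathcal X\,\#\mathcal S$ and $\#\mathcal Y\,\#\mathcal T$ are both at most $K\mathcal J$. So the last term can be absorbed when $B$ is a large multiple of $K^{2/c}$. It follows that $K^{-1}\#\mathcal Y\,\#\mathcal T\lesssim K^{2n/c}\delta^n\#\mathcal X\,\#\mathcal Y$.
\end{proof}

\subsection{Uniform subsets}
We also need a standard pigeonholing lemma.

\begin{lemma}\label{lem:uniform}
Let $\pi_1,\dots,\pi_r$ be maps on a nonempty finite set $\Omega$, and let $\Xi:=(1+\log_2\#\Omega)^r$. There is a subset of cardinality at least $\#\Omega/(2\Xi)$ on which, for each $i$, the nonempty fibers of $\pi_i$ have the same size up to a factor $4r\Xi$.
\end{lemma}

\begin{proof}
There are dyadic numbers $N_i$ such that, for at least $\#\Omega/\Xi$ elements, the $\pi_i$-fiber in $\Omega$ has size in $[N_i,2N_i)$ for every $i$. Keep only these elements. They meet at most $\#\Omega/N_i$ fibers of $\pi_i$. Now repeatedly delete any nonempty $\pi_i$-fiber with fewer than $N_i/(2r\Xi)$ remaining elements. In total this removes at most $\#\Omega/(2\Xi)$ elements.
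\end{proof}

\section{Proof of Theorem~\ref{thm:planks}}\label{sec:proof}

A convex set $V\subset\R^{n+1}$ that contains a ball of radius $r$ can be covered by $O(|V|/r^{n+1})$ such balls. Hence
\begin{equation}\label{eq:convex}
 \nu(V)\lesssim|V|/r.
\end{equation}
With \eqref{eq:norms}, this gives $\nu(P)\lesssim\rho^{-m}|P|$ for $P\in\mathbb P(\rho)$. That is the case $p=1$ of the theorem, with $\epsilon=0$. By the Marcinkiewicz interpolation theorem, the case $\epsilon>0$ reduces to the following restricted weak type estimate.

\begin{proposition}\label{prop:rich}
Let $\mathcal P\subset\mathbb P(\rho)$ be finite and let $M$ be a positive integer. Let $F$ be the set of points lying in at least $M$ planks of $\mathcal P$. Then, for every $\epsilon>0$,
\[
 \nu(F)\lesssim_\epsilon\rho^{-m-\epsilon}M^{-m-1}\sum_{P\in\mathcal P}|P|.
\]
\end{proposition}

We prove the proposition in the next three subsections. The case $\epsilon=0$ of Theorem~\ref{thm:planks} is treated in Subsection~\ref{sub:loss}.

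\subsection{Setup}
Planks have diameter $O(1)$, so we may replace $F$ by its intersection with one dyadic unit cube. Suppose that the estimate fails for some $\epsilon_0>0$. Take a sequence of data $(\gamma,\nu,\rho,\mathcal P,M)$ for which the ratio of the two sides tends to infinity. We suppress the index of the sequence.

We have $M\le\rho^{-1}$, $\nu(F)\lesssim1$ and $|P|\gtrsim\rho^{mn}$. Hence $\rho=2^{-k}\to0$, and the quantities $\nu(F)$, $M$ and $\sum|P|$ lie between $\rho^C$ and $\rho^{-C}$. Fix a nonprincipal ultrafilter on the indices. Limits in the index, and the notation $o(1)$ in exponents of $\rho$, refer to this ultrafilter. Write
\[
 \Log u:=\lim\frac{\log u}{\log(1/\rho)}.
\]
We shall reach a contradiction by proving that
\begin{equation}\label{eq:goal}
 \Log\nu(F)\le m-(m+1)\Log M+\Log\sum_{P\in\mathcal P}|P|.
\end{equation}

Let $m':=\lceil m\rceil+1$. Choose a maximal set $\mathcal Z\subset F$ that has at most $(r/\rho^{m'})^n$ points in each dyadic cube of side $r\in[\rho^{m'},1]$. Every point of $F$ lies in a cube for which equality holds. The maximal such cubes are disjoint, so $\#\mathcal Z\gtrsim\rho^{-nm'}\nu(F)$. For each $z\in\mathcal Z$, choose $M$ planks of $\mathcal P$ that contain $z$. They belong to distinct intervals of $\mathcal D_k$. Let $\Omega$ be the resulting set of $M\#\mathcal Z$ pairs, each consisting of a point and an interval.

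Let $q:=\lfloor\log\log k\rfloor$ and $\rho_a:=2^{-\lfloor k\lfloor qa\rfloor/q\rfloor}$. Thus $\rho_a=\rho^{a+o(1)}$, and $\rho_a=\rho^a$ for integers $a$. For $0\le a\le m'$ and $0\le g\le1$, we attach the following \emph{labels} to an element of $\Omega$ with point $z=(x,t)$:
\begin{itemize}
\item $Z$ is the point $z$;
\item $T_a$ is the dyadic interval of length $\rho_a$ containing $t$;
\item $S_g$ is the dyadic interval of length $\rho_g$ containing the interval of the element;
\item $B_{a,g}$ is the pair formed by $J=S_g$ and the dyadic cube of side $\rho_a$ containing $\Lambda_Jz$.
\end{itemize}
There are $O(q^2)$ distinct labels, and hence $k^{o(1)}$ sets of labels. Also $\log\#\Omega=O(k)$. First pigeonhole the dyadic sizes of the numbers $|\det L_{S_g}|$. Then apply Lemma~\ref{lem:uniform} to all sets of labels. We retain a fraction $\rho^{o(1)}$ of $\Omega$, which we again call $\Omega$. On this set
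\[
 |\det L_{S_g}|=\rho^{v(g)+o(1)},
\]
where $v(0)=0$ and $v$ is Lipschitz by Lemma~\ref{lem:basic}(3).

For finite tuples $\pi,\pi'$ of labels, put
\[
 H(\pi):=\Log\#\pi(\Omega),\qquad H(\pi'\mid\pi):=H(\pi,\pi')-H(\pi).
\]
By uniformity,
\begin{equation}\label{eq:fibers}
 \pi'\text{ takes }\rho^{-H(\pi'\mid\pi)+o(1)}\text{ values on every nonempty fiber of }\pi.
\end{equation}
In particular, conditioning on more labels can only decrease $H(\pi'\mid\pi)$. If $H(\pi\mid\pi'')=0$, it follows that
\begin{equation}\label{eq:mono}
 H(\pi'\mid\pi'')=H(\pi'\mid\pi,\pi'')\le H(\pi'\mid\pi).
\end{equation}

We have $H(Z)=\Log\#\mathcal Z$ and $H(S_1\mid Z)=\Log M$. Indeed, both inequalities $\le$ are clear, and the two quantities add up to $\Log\#\Omega$. The function $\sigma(g):=H(S_g\mid Z)$ is nondecreasing and $1$-Lipschitz, with $\sigma(0)=0$. Define
\[
 d(g):=1-\sigma'(g),\qquad\Phi(a,g):=H(B_{a,g})-na-v(g)-\sigma(g).
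\]
The values of $B_{0,1}$ correspond to planks of $\mathcal P$ of volume $\rho^{v(1)+o(1)}$. A fiber of $B_{a,0}$ involves $O((\rho_a/\rho^{m'})^n)$ points of $\mathcal Z$. Therefore
\[
 \Phi(0,1)\le\Log\sum_{P\in\mathcal P}|P|-\Log M,\qquad\Phi(a,0)\ge\Log\nu(F),\qquad\int_0^1d(g)\,dg=1-\Log M.
\]
So \eqref{eq:goal} will follow from
\begin{equation}\label{eq:goal2}
 \inf_a\Phi(a,0)\le\Phi(0,1)+m\int_0^1d(g)\,dg.
\end{equation}

\subsection{Two inequalities for $\Phi$}
By \eqref{eq:norms} and the nesting of dyadic cubes,
\begin{equation}\label{eq:nested}
 H(B_{a,g}\mid B_{a',g'})=0,\qquad H(B_{a',g'}\mid B_{a,g})\lesssim(a'-a)+(g'-g)\qquad(a\le a',\ g\le g').
\end{equation}
Hence $\Phi$ is Lipschitz. For $\theta\geq0$, so are the functions
\[
 \Delta_\theta(a,g):=H(T_{a+\theta}\mid B_{a,g}),\qquad\Sigma_\theta(a,g):=H(S_{g+\theta}\mid B_{a,g}),
\]
which take values in $[0,\theta]$. By \eqref{eq:mono} and \eqref{eq:nested}, $\Delta_\theta$ is nonincreasing in $g$, and $\Sigma_\theta$ is nonincreasing in $a$. Since $Z$ and $S_g$ determine $B_{a,g}$, we also have
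\begin{equation}\label{eq:Sigma}
 \Sigma_\theta(a,g)\ge H(S_{g+\theta}\mid Z,S_g)=\sigma(g+\theta)-\sigma(g).
\end{equation}
Finally, set
\[
 h(a,g):=\liminf_{\theta\to0^+}\Delta_\theta(a,g)/\theta\in[0,1].
\]
This Borel function is nonincreasing in $g$. It measures the local dimension of the configuration along the planks.

\begin{lemma}\label{lem:diagonal}
Whenever $a+m\theta\le m'$ and $g+\theta\le1$, we have
\[
 \Phi(a+m\theta,g)\le\Phi(a,g+\theta)+\Delta_{m\theta}(a,g+\theta).
\]
\end{lemma}

\begin{proof}
Fix values of $B_{a,g+\theta}$ and $T_{a+m\theta}$, and write $I=S_{g+\theta}$ and $J=S_g$. By \eqref{eq:transition}, the spatial component of $\Lambda_Jz$ lies within $O(\rho_{a+m\theta})$ of a fixed translate of $\rho_aL_J^{-1}L_I[0,1)^n$. This parallelepiped has volume $\rho^{na+v(g+\theta)-v(g)+o(1)}$. By Lemma~\ref{lem:basic}(3), it contains a ball of radius $\rho^{a+m\theta+o(1)}$. Counting cubes by volume, we find
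\[
 H(B_{a+m\theta,g}\mid B_{a,g+\theta},T_{a+m\theta})\le nm\theta-v(g+\theta)+v(g).
\]
Since $B_{a,g+\theta}$ determines $S_{g+\theta}$, it follows that
\begin{align*}
 H(B_{a+m\theta,g})+\Sigma_\theta(a+m\theta,g)&=H(B_{a+m\theta,g},S_{g+\theta})\\
 &\le H(B_{a,g+\theta})+\Delta_{m\theta}(a,g+\theta)+nm\theta-v(g+\theta)+v(g).
\end{align*}
Now use \eqref{eq:Sigma} and rearrange.
\end{proof}

\begin{lemma}\label{lem:vertical}
At almost every $(a,g)$ with $h(a,g)>d(g)$, we have $\partial_g\Phi(a,g)\ge0$.
\end{lemma}

\begin{proof}
\emph{Step 1: product structure.} Write $\theta^*:=2\theta/\beta$ and
\[
 \mathcal E_\theta(a,g):=\big[\Delta_\theta(a,g)-\Delta_\theta(a,g+\theta^*)\big]+\big[\Sigma_{\theta^*}(a,g)-\Sigma_{\theta^*}(a+\theta,g)\big].
\]
Set $\mathcal E_\theta:=0$ where the parameters are out of range. Both brackets are nonnegative. The integral of the first in $g$ telescopes, as does the integral of the second in $a$, and each is at most $\theta\theta^*$. Hence $\iint\mathcal E_\theta\lesssim\theta^2$, and $\sum_l2^l\mathcal E_{2^{-l}}$ is integrable. So for almost every $(a,g)$,
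\begin{equation}\label{eq:small}
 \mathcal E_\theta(a,g)/\theta\to0\quad\text{as }\theta=2^{-l}\to0.
\end{equation}

Fix an interior point at which \eqref{eq:small} holds, $\partial_g\Phi$ and $\sigma'$ exist, and $h(a,g)>d(g)$. Choose $\alpha,\alpha'$ with $d(g)<1-\alpha'<\alpha<h(a,g)$. By \eqref{eq:Sigma}, for all small $\theta=2^{-l}$,
\begin{equation}\label{eq:dims}
 \Delta_{\theta'}(a,g)\ge\alpha\theta',\qquad\Sigma_{\theta'}(a,g)\ge\alpha'\theta'\qquad(0\le\theta'\le\theta).
\end{equation}

\emph{Step 2: the incidence configuration.} Fix such a $\theta$. For each term of the sequence, choose a nonempty fiber $\Omega_0$ of $B_{a,g}$. Let $J$ be its interval, and let $z_0$ be the lower corner of its cube. We use the coordinates
\[
 (\tilde x,\tilde t):=\rho_a^{-1}(\Lambda_Jz-z_0)\in[0,1)^{n+1},
\]
and put $\delta:=\rho_{a+\theta}/\rho_a=\rho^{\theta+o(1)}$. The values of $B_{a+\theta,g}$ on $\Omega_0$ become $\delta$-cubes. Let $\mathcal X$ be the set of their lower corners. Let $\mathcal T$ be the set of last coordinates of these corners; it corresponds to the values of $T_{a+\theta}$. Let $\mathcal S$ be the set of points $\tilde s_I$, as $I$ runs over the values of $S_{g+\theta^*}$ on $\Omega_0$.

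Fix a value of $B_{a,g+\theta^*}$ on $\Omega_0$, with interval $I$. By \eqref{eq:transition}, the vector $\tilde x-\tilde t\gamma_J(\tilde s_I)$ varies over the corresponding elements of $\Omega_0$ by at most
\[
 O(\|L_J^{-1}L_I\|)\le\rho^{2\theta+o(1)}\le\delta.
\]
Choose $y\in\delta\Z^n$ within $O(\delta)$ of these vectors. Let $\mathcal Y$ be the set of all pairs $(y,\tilde s_I)$ so obtained. Every element of $\Omega_0$ then produces a pair in $\mathcal X\times\mathcal Y$ that is incident for the curve $\gamma_J\in\mathfrak C$, with $C_1=O(1)$.

We check the hypotheses of Lemma~\ref{lem:incidence} by means of \eqref{eq:fibers}. First,
\[
 \Log\#\mathcal T=\Delta_\theta(a,g),\qquad\Log\#\mathcal S=\Sigma_{\theta^*}(a,g).
\]
Each element of $\mathcal X$ is incident to at least $\rho^{-\Sigma_{\theta^*}(a+\theta,g)+o(1)}$ elements of $\mathcal Y$, because so many values of $S_{g+\theta^*}$ occur with it. Likewise, each element of $\mathcal Y$ is incident to at least $\rho^{-\Delta_\theta(a,g+\theta^*)+o(1)}$ elements of $\mathcal X$. Here we use that, by \eqref{eq:mono} and \eqref{eq:nested},
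\[
 H(T_{a+\theta}\mid B_{a,g+\theta^*},B_{a,g})=\Delta_\theta(a,g+\theta^*).
\]

Next, fix $\theta'\in[0,\theta]$. A dyadic interval of length $\rho_{a+\theta'}/\rho_a$ contains at most a fraction $\rho^{\Delta_{\theta'}(a,g)+o(1)}$ of $\mathcal T$. A dyadic interval of length $\rho_{g+\theta'}/\rho_g$ contains at most a fraction $\rho^{\Sigma_{\theta'}(a,g)+o(1)}$ of $\mathcal S$. Using \eqref{eq:dims} on arbitrarily fine finite nets of values $\theta'$, we obtain \eqref{eq:frostman} with a constant $\rho^{-o(1)}$. So Lemma~\ref{lem:incidence} applies with $\Log K=\mathcal E_\theta(a,g)$.

\emph{Step 3: conclusion.} That lemma gives
\[
 H(B_{a+\theta,g})-H(B_{a,g})=\Log\#\mathcal X\ge n\theta+\Delta_\theta(a,g)-C\mathcal E_\theta(a,g),
\]
with $C$ independent of $\theta$. Combine this with Lemma~\ref{lem:diagonal}, used with $\theta/m$ in place of $\theta$, and with the monotonicity of $\Delta_\theta$. We get
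\[
 \Phi(a,g)+\Delta_\theta(a,g)-C\mathcal E_\theta(a,g)\le\Phi(a+\theta,g)\le\Phi(a,g+\theta/m)+\Delta_\theta(a,g).
\]
Cancel $\Delta_\theta(a,g)$, divide by $\theta$, and use \eqref{eq:small}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rich}}
We descend from $g=1$ to $g=0$. The path is diagonal while $h$ is small, and vertical once $h$ is large. Precisely, let $0\le g_0<g_1\le1$, $0\le a_1\le m(1-g_1)$ and $\alpha>0$. We claim that there is an $a_0\in[a_1,a_1+m(g_1-g_0)]$ with
\begin{equation}\label{eq:path}
 \Phi(a_0,g_0)\le\Phi(a_1,g_1)+m\alpha(g_1-g_0)+C_\Phi\big|\{g\in[g_0,g_1]:d(g)>\alpha\}\big|,
\end{equation}
where $C_\Phi$ is the Lipschitz constant of $\Phi$.

Let $\mathcal G$ be the set of $a$ for which the implication in Lemma~\ref{lem:vertical} holds for almost every $g$. It has full measure by Fubini's theorem. Put $\psi(u):=\Phi(a_1+mu,g_1-u)$ for $0\le u\le g_1-g_0$. By Lemma~\ref{lem:diagonal}, $\psi'(u)\le m\,h(a_1+mu,g_1-u)$ wherever the derivative exists. Let
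\[
 U:=\{u\in[0,g_1-g_0]:a_1+mu\in\mathcal G,\ h(a_1+mu,g_1-u)>\alpha\}.
\]
If $U$ is empty, then $\psi'\le m\alpha$ a.e., and we take $a_0=a_1+m(g_1-g_0)$.

Otherwise let $u_*=\inf U$, so that $\psi(u_*)\le\psi(0)+m\alpha u_*$. Take $u\in U$ and $a=a_1+mu$. Since $h$ is nonincreasing in $g$, we have $h(a,g)>\alpha$ for all $g\le g_1-u$. Thus $\partial_g\Phi(a,g)\ge0$ for almost every such $g$ with $d(g)\le\alpha$. Hence
\[
 \Phi(a_1+mu,g_0)\le\psi(u)+C_\Phi\big|\{g\in[g_0,g_1]:d(g)>\alpha\}\big|.
\]
Letting $u\to u_*$ within $U$ proves \eqref{eq:path}.

Fix $\eta>0$. Starting from $(0,1)$, apply \eqref{eq:path} successively on the intervals of $\mathcal D_l$. On each interval take $\alpha$ to be $\eta$ plus the average of $d$. By the Lebesgue differentiation theorem, the total measure of the sets $\{d>\alpha\}$ tends to zero as $l\to\infty$. Letting $l\to\infty$ and then $\eta\to0$ gives \eqref{eq:goal2}. This proves the proposition, and with it Theorem~\ref{thm:planks} for $\epsilon>0$. \qed

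\subsection{Removing the $\epsilon$-loss}\label{sub:loss}
Now let $\gamma\in\mathfrak C$ have doubling curvatures. Fix a finite family $\mathcal P\subset\mathbb P(\rho)$. For an interval $J$, let $\mathcal P_J$ consist of the planks of $\mathcal P$ whose intervals lie in $J$, and put $f_J:=\sum_{P\in\mathcal P_J}\mathbf 1_P$. We first show that separated directions gain a power of $\rho$.

\begin{lemma}\label{lem:bilinear}
If $\operatorname{dist}(J_1,J_2)\ge1/4$, then
\[
 \int\min(f_{J_1},f_{J_2})\,d\nu\lesssim\rho^{\beta_0/2}\rho^{-m}\sum_{P\in\mathcal P}|P|.
\]
\end{lemma}

\begin{proof}
For $\zeta=(\xi,c)$, write the functions in \eqref{eq:chain} as $\ell_j(s)=\zeta\cdot e_j(s)$. Thus $e_0(s)=(\gamma(s),1)$. By \eqref{eq:widths} with $I=[0,1]$, we have $|\zeta|\sim\sum_{j=0}^n|\zeta\cdot e_j(s)|$. So $e_0(s),\dots,e_n(s)$ is a basis of bounded distortion. For $P\in\mathbb P_I$, the width of $P$ in the direction $\zeta$ is comparable to
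\[
 |\ell_0(s_I)|+|\xi|_I\sim\sum_{j=0}^nW_j(I)|\zeta\cdot e_j(s_I)|.
\]
Hence $P$ is comparable to a box with edges $W_j(I)e_j(s_I)$, $0\le j\le n$.

Define $\zeta(s)$ by $\zeta(s)\cdot e_j(s)=0$ for $j<n$ and $\zeta(s)\cdot e_n(s)=1$. The corresponding function $\ell_0$ vanishes at $s$ and is monotone on each side of $s$. For $|s-s'|\ge1/4$, \eqref{eq:widths} therefore gives $|\zeta(s)\cdot e_0(s')|\gtrsim1$. On the other hand, $\zeta(s')\cdot e_0(s')=0$. So the lines spanned by $\zeta(s)$ and $\zeta(s')$ make an angle $\gtrsim1$.

Put $\delta=\rho^m$ and $r=\rho^{-\beta_0}\delta$. For $|I|=\rho$ we have $W_n(I)\gtrsim\delta$ by \eqref{eq:W}, and so $W_{n-1}(I)=W_n(I)/\omega_n(I)\gtrsim r$. For $P\in\mathbb P_I$, let $w_P:=\min(W_n(I),r)$. Tile $\R^{n+1}$ by cubes $Q$ of side $r$. The plank $P$ meets $O(|P|/(w_Pr^n))$ of them. Each set $P\cap Q$ lies in a slab with normal $\zeta(s_I)$ and thickness $O(w_P)$.

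For $P\in\mathcal P_{J_1}$ and $P'\in\mathcal P_{J_2}$, transversality and \eqref{eq:convex} give $\nu(P\cap P'\cap Q)\lesssim w_Pw_{P'}r^{n-1}/\delta$. By Cauchy--Schwarz,
\[
 \int_Q\min(f_{J_1},f_{J_2})\,d\nu\le\Big(\nu(Q)\int_Qf_{J_1}f_{J_2}\,d\nu\Big)^{1/2}\lesssim(r\delta)^{-1/2}\sum_{P\in\mathcal P:\,P\cap Q\neq\varnothing}w_Pr^n.
\]
Summing over $Q$ proves the lemma.
\end{proof}

We finish with a broad--narrow argument in the spirit of \cite{BG}. Let $\rho=2^{-k}$; the case $k=0$ is trivial. Consider the intervals $J\subset[0,1)$ formed by four consecutive dyadic intervals of length $2^l\rho$. Define
\[
 b_l:=\max\ \min(f_{J_1},f_{J_2}),
\]
where the maximum is over all such $J$ and all pairs $J_1,J_2$ of distinct, nonadjacent quarters of $J$. Let $M_l$ be the maximum of $f_{J'}+f_{J''}$ over adjacent dyadic intervals $J',J''$ of length $2^l\rho$. At any point, the quarters $J'$ of $J$ with $f_{J'}>b_l$ are pairwise adjacent. Hence $M_{l+1}\le M_l+4b_l$, and
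\begin{equation}\label{eq:bn}
 \sum_{P\in\mathcal P}\mathbf 1_P=M_{k-1}\le2\cdot\mathbf 1_{\bigcup\mathcal P}+4\sum_{l=0}^{k-2}b_l.
\end{equation}

Fix $J$. By \eqref{eq:transition}, $\Lambda_J$ maps $\mathcal P_J$ to a family of planks for $\gamma_J$ at the scale $\rho/|J|=2^{-l-2}$. The matrices defining these planks are $L_J^{-1}L_I$. By \eqref{eq:norms} and \eqref{eq:convex}, the image of $\nu$ under $\Lambda_J$ is $O(|J|^{-m}|\det L_J|)$ times an $n$-dimensional measure. Apply Lemma~\ref{lem:bilinear}, and the case $\epsilon>0$ of Theorem~\ref{thm:planks}, to $\gamma_J$. Undo the rescaling and sum over $J$. For $1<p_1<m+1$ and every $\epsilon>0$, this gives
\[
 \int b_l\,d\nu\lesssim2^{-l\beta_0/2}\rho^{-m}\sum_{P\in\mathcal P}|P|,\qquad\int b_l^{p_1}\,d\nu\lesssim_\epsilon2^{l\epsilon}\rho^{-m}\sum_{P\in\mathcal P}|P|.
\]
Let $1\le p<p_1$. H\"older's inequality, with $\epsilon$ small, yields $\int b_l^p\,d\nu\lesssim2^{-cl}\rho^{-m}\sum|P|$ for some $c>0$. By \eqref{eq:bn} and the case $p=1$,
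\[
 \int\Big(\sum_{P\in\mathcal P}\mathbf 1_P\Big)^pd\nu\lesssim_p\rho^{-m}\sum_{P\in\mathcal P}|P|\qquad(1\le p<m+1).
\]
Marcinkiewicz interpolation extends this to arbitrary coefficients $c_P$. The proof of Theorem~\ref{thm:planks} is complete. \qed

\end{document}
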